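# Uniqueness and gradient regularity for the doubly nonlinear equation $|u_t|^{p-2}u_t=\Delta_p u$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ we prove that weak and viscosity solutions of $|u_t|^{p-2}u_t=\Delta_pu$ have a Hölder continuous spatial gradient. For $p>2$ they are also locally Lipschitz in time. Every weak solution is a viscosity solution, and nonnegative weak solutions satisfy Harnack's inequality. Weak solutions of the Dirichlet problem are unique for continuous data, and for all finite-energy data when $p\ge n$ (in Lipschitz domains if $p=n$). The underlying comparison principle holds for a general class of equations $\beta(u_t)=\operatorname{div}F_\xi(x,Du)$. Finally, the convergence of the rescaled flow to a ground state is uniform, for every $p$ and every bounded domain.

## 1. Introduction

Let $1<p<\infty$, $p'=p/(p-1)$ and $J(s)=|s|^{p-2}s$. We study
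$$J(u_t)=\Delta_pu, \tag{1.1}$$
the gradient flow of the $p$-Dirichlet energy in $L^p$. We write $u(t)=u(\cdot,t)$, and $D$ is the spatial gradient.

A *local weak solution* in an open set $\mathcal O\subset\mathbb R^n\times\mathbb R$ is a function $u\in W^{1,p}_{\rm loc}(\mathcal O)$ satisfying (1.1) in distributions. Let $\Omega\subset\mathbb R^n$ be a bounded domain and $g\in W^{1,p}_0(\Omega)$. A *weak solution with datum $g$* is a local weak solution in $\Omega\times(0,\infty)$ with $u(0)=g$ such that, for all $T$,
$$u\in L^\infty(0,T;W^{1,p}_0(\Omega)),\qquad u_t\in L^p(\Omega\times(0,T)).$$
Then $u(t)\in W^{1,p}_0(\Omega)$ for every $t$. We write $C_0(\Omega)$ for the continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$.

A function $\phi\in C^{2,1}$ is *flat* at $(x_0,t_0)$ if $|\phi(x,t_0)-\phi(x_0,t_0)|\le C|x-x_0|^k$ for some $k>\max\{2,p'\}$. We then set $\Delta_p\phi(x_0,t_0)=0$. An upper semicontinuous $u$ is a *viscosity subsolution* if $J(\phi_t)\le\Delta_p\phi$ at every local maximum of $u-\phi$. When $p<2$ this is required only if $D\phi\ne0$ or $\phi$ is flat at that point, following [OS]. Supersolutions are defined symmetrically, and a *viscosity solution* is both.

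### Previous results

Weak solutions exist [Co, HL1]. The classical uniqueness criteria for doubly nonlinear evolutions [CV, Co] require one of the two operators to be linear and self-adjoint. They do not apply when $p\neq2$.

Let $\lambda_p$ be the first Dirichlet eigenvalue of $-\Delta_p$ and $\mu=\lambda_p^{1/(p-1)}$. Hynd and Lindgren [HL1] proved that every weak solution satisfies
$$e^{\mu t}u(t)\to\psi\quad\text{in }W^{1,p}_0(\Omega), \tag{1.2}$$
where $\psi$ is zero or a first eigenfunction (a ground state). They left three questions open:

1. Are weak solutions unique?
2. Is every weak solution a viscosity solution?
3. Is the convergence in (1.2) uniform for all $p>1$, as it is for $p>n$?

The best regularity result I know of is [HL2]. For $p\ge2$, viscosity solutions are locally Lipschitz in $x$ and Hölder in $t$ with exponent $1/p'$. That paper deduces uniform convergence in (1.2) for viscosity solutions when $p\ge2$, the domain is regular, and the datum is continuous and dominated by a ground state. Its authors expect solutions to be $C^1$ in space but leave this open. They add that any better time exponent may be very delicate to obtain.

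### New results

**Theorem A (regularity).** Let $1<p<\infty$, and let $u$ be a local weak solution or a viscosity solution of (1.1) in $\mathcal O$. Let $\theta=1$ if $p>2$, and let $\theta\in(0,p-1)$ if $p\le2$. There is $\alpha=\alpha(n,p)>0$ such that, for every compact $K\subset\mathcal O$,
$$\|Du\|_{C^\alpha(K)}+\sup_{(x,t),(x,s)\in K}\frac{|u(x,t)-u(x,s)|}{|t-s|^\theta}\le C(n,p,\theta,K,\mathcal O)\operatorname*{osc}_{\mathcal O}u .$$

**Theorem B (weak solutions).** Every local weak solution of (1.1) has a continuous representative, and this is a viscosity solution. For $p>2$, every viscosity solution is a local weak solution.

If $u\ge0$ is a local weak solution in $\Omega\times(0,T)$, $K\subset\Omega$ is compact and $0<t_1<t_2<T$, then $\sup_Ku(t_1)\le C\inf_Ku(t_2)$, with $C$ independent of $u$.

For $p>2$ it follows that $\Delta_pu(t)$ is locally bounded. In the plane, such functions are locally $C^{1,1/(p-1)}$ by [ATU]. This spatial regularity is optimal, as the solution $n^{1/(p-1)}t+|x|^{p'}/p'$ shows.

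The comparison principle holds for the more general equation
$$\beta(u_t)=\mathcal Au:=\operatorname{div}F_\xi(x,Du). \tag{1.3}$$
Here $\beta:\mathbb R\to\mathbb R$ is an increasing bijection with $|\beta(s)|\le C(1+|s|^{p-1})$. The function $F$ is measurable in $x$, convex and $C^1$ in $\xi$, and satisfies $c|\xi|^p\le F\le C(1+|\xi|^p)$. Weak solutions are defined as before.

**Theorem C (uniqueness).**

(i) Let $\Omega$ be any bounded domain, and let $u,v$ be weak solutions of (1.3) with data in $W^{1,p}_0(\Omega)\cap C_0(\Omega)$. Then
$$\|(u(t)-v(t))_+\|_\infty\le\|(u(0)-v(0))_+\|_\infty\qquad(t\ge0).$$
In particular, weak solutions are unique for such data, and hence for all data in $W_0^{1,p}(\Omega)$ if $p>n$.

(ii) Let $\Omega$ be Lipschitz, and let $u,v$ be weak solutions of (1.1) with arbitrary data in $W^{1,p}_0(\Omega)$. Then $\|u(t)-v(t)\|_\infty$ is finite and nonincreasing for $t>0$. If $p=n$, the weak solution is unique for every datum.

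**Theorem D (large time).** For every $p>1$, every bounded domain and every weak solution of (1.1) with datum in $W_0^{1,p}(\Omega)$, the convergence (1.2) holds uniformly in $\Omega$ and in $C^1_{\rm loc}(\Omega)$.

I do not prove uniqueness for discontinuous data when $p<n$. For $p<2$, I prove neither the Lipschitz bound in time nor the converse in Theorem B. The conjecture in [HL1] on the case $p=\infty$ is not addressed.

### Method

The first idea is that the maximum over time of a suitably tilted weak solution is an *elliptic* subsolution. We prove this from convexity alone. Doubling only the time variable then reduces parabolic comparison to elliptic comparison. Energy inequalities for maximal functions of flows that are linear in $u_t$ appear in [CS, BES].

The second idea is a two-point maximum principle in which the equation is weighted differently at the two points. This produces a gain wherever $|u_t|$ is large, and gives a time exponent above the scaling exponent $1/p'$. On small scales the solution is then almost stationary, and elliptic theory gives $C^{1,\alpha}$. The argument is a nonsmooth relative of the Bernstein estimate in [LLYZ] for $u_t=\Delta_pu$.

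## 2. The maximum over time

Let $U\subset\mathbb R^n$ be bounded and open, $I=(t_1,t_2)$, and $E(z)=\int_UF(x,Dz)\,dx$. Throughout this section,
$$w\in W^{1,p}(U\times I),\qquad \mathcal Aw=f\in L^{p'}(U\times I).$$
We use the representative of $w$ that is absolutely continuous on $\overline I$ for a.e. $x$. Then $\max_t|w|\in L^p(U)$.

**Lemma 2.1.** Let $z\in W^{1,p}(U)$ with $z\ge w(t_1)$, and put $M=\max\{z,\max_{t\in\overline I}w(t)\}$. Then $M\in W^{1,p}_{\rm loc}(U)$. Suppose in addition that
$$(w(t)-z)_+\in W^{1,p}_0(U)\quad\text{for a.e. }t. \tag{2.1}$$
Then $M-z\in W_0^{1,p}(U)$, and
$$E(M)+\int_Uh\,(M-z)\le E(z) \tag{2.2}$$
for every $h\in L^{p'}(U)$ such that $f\ge h$ a.e. on $\{w>z,\ w_t>0\}$.

*Proof.* Let $0\le\chi\in C_c^\infty(U)$. If (2.1) holds, take $\chi\equiv1$ instead. Put $G=\chi f+F_\xi(x,Dw)\cdot D\chi\in L^{p'}(U\times I)$. For a.e. $t$ we have $w(t)\in W^{1,p}(U)$ and
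$$\int\chi F_\xi(x,Dw(t))\cdot D\varphi=-\int G(t)\varphi \tag{2.3}$$
for all $\varphi\in W^{1,p}(U)$ with $\chi\varphi\in W^{1,p}_0(U)$.

Consider grids $s_0=t_1$ and $s_j=t_1+\sigma+(j-1)\ell$ for $1\le j\le N$, where $0<\sigma<\ell$ and $s_N$ is the last node in $I$. The average over $\sigma$ of
$$\sum_j\int_{s_{j-1}}^{s_j}\|G(s_j)-G(t)\|_{p'}^{p'}\,dt$$
tends to zero with $\ell$, by continuity of translations. So we can choose grids with $\ell\to0$ for which this sum tends to zero and (2.3) holds at $s_1,\dots,s_N$.

Put $m_0=z$, $m_j=\max\{m_{j-1},w(s_j)\}$ and $d_j=m_j-m_{j-1}$. Almost everywhere, $Dm_j=Dw(s_j)$ on $\{d_j>0\}$ and $Dd_j=0$ elsewhere. Convexity therefore gives
$$F(x,Dm_j)-F(x,Dm_{j-1})\le F_\xi(x,Dw(s_j))\cdot Dd_j .$$
Since $0\le d_j\le(w(s_j)-z)_+$, we may take $\varphi=d_j$ in (2.3). Since $m_{j-1}\ge\max\{z,w(s_{j-1})\}$, we also have
$$0\le d_j\le\int_{s_{j-1}}^{s_j}(w_t)_+\mathbf 1_{\{w>z\}}\,dt .$$
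Summing over $j$, we obtain for any $h\in L^{p'}(U)$
$$\begin{aligned}\int\chi\big(F(x,Dm_N)-F(x,Dz)\big)+\int h(m_N-z)&\le\sum_j\int(h-G(s_j))\,d_j\\ &\le\iint_{\{w>z\}}(h-G)_+(w_t)_++o(1).\end{aligned}$$
As $\ell\to0$, $m_N\to M$ in $L^p$ by dominated convergence. Coercivity and weak lower semicontinuity now give all the assertions. For (2.2), note that $G=f$, so the last integral vanishes. ∎

**Corollary 2.2.**

(a) Let $z$ satisfy the hypotheses of Lemma 2.1, including (2.1). Suppose $h'<h$ are constants with $\mathcal Az\le h'$ and $f\ge h$ on $\{w_t>0\}$. Then $w\le z$.

(b) Let $F=|\xi|^p/p$ and $M=\max_tw$. Suppose $f\ge h$ on $\{w_t>0\}$, where $0\ge h\in L^{p'}(U)$. Assume either that $w(t_1)=0$, or that $w(t_1)\in W^{1,p}(U)$ and $w(t_1)\le M-1$. Then $M\in W^{1,p}_{\rm loc}(U)$ and $\Delta_pM\ge h$.

*Proof.* (a) Convexity gives $E(M)\ge E(z)-h'\int(M-z)$. Together with (2.2), this forces $M=z$.

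(b) Lemma 2.1 with $z=w(t_1)$ gives $M\in W^{1,p}_{\rm loc}$. Take $0\le\varphi\in C_c^\infty(U)$, and shrink $U$ so that $M\in W^{1,p}(U)$. For small $\varepsilon>0$, apply (2.2) with $z=(M-\varepsilon\varphi)_+$ in the first case and $z=M-\varepsilon\varphi$ in the second. In both cases
$$E(M)+\varepsilon\int h\varphi\le E(z)\le E(M-\varepsilon\varphi).$$
Differentiate at $\varepsilon=0$. ∎

The corresponding statements for minima follow by a change of sign. Indeed, if $u$ solves (1.3), then $-u$ solves it with $-\beta(-s)$ and $F(x,-\xi)$.

## 3. The comparison principle

**Lemma 3.1.** A weak solution $u$ of (1.3) with datum $g\in W_0^{1,p}(\Omega)\cap C_0(\Omega)$ is bounded on bounded time intervals, and $\|u(t)-g\|_\infty\to0$ as $t\to0$.

*Proof.* Fix $\varepsilon>0$ and $g_0\in C_c^\infty(\Omega)$ with $\|g-g_0\|_\infty\le\varepsilon$. Let $y$ minimize $E(g_0+y)+\Lambda\int|y|$ over $W^{1,p}_0(\Omega)$. Then $|\mathcal A(g_0+y)|\le\Lambda$ and $\Lambda\|y\|_1\le E(g_0)$.

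Let $A_l=\{|y|>l\}$. Comparing $y$ with its truncation at $\pm l$ gives $\int_{A_l}|Dy|^p\le C|A_l|$, with $C$ independent of $\Lambda$. By the Sobolev and Hölder inequalities,
$$\Theta(l):=\int(|y|-l)_+\le C|A_l|^{1+1/n}=C(-\Theta'(l))^{1+1/n}\quad\text{for a.e. }l.$$
Integrating gives $\|y\|_\infty\le C\|y\|_1^{1/(n+1)}$, which is at most $\varepsilon$ for large $\Lambda$.

Choose $K>0$ with $\beta(K)>\Lambda$. Corollary 2.2(a), with $w=u-Kt$ and $z=g_0+y+2\varepsilon$, gives $u\le g+4\varepsilon+Kt$. The lower bound is symmetric. ∎

**Proof of Theorem C(i).** Let $k_0=\|(u(0)-v(0))_+\|_\infty$ and suppose the conclusion fails. Then there are $T,\varepsilon,\sigma>0$ such that, for every $\delta>0$, the function
$$\Phi(x,t,s)=u(x,t)-v(x,s)-\frac{(t-s)^2}\delta-\varepsilon t$$
satisfies $S:=\operatorname{ess\,sup}_x\max_{[0,T]^2}\Phi\ge k_0+\sigma$. By Lemma 3.1, $S$ is finite.

*Step 1: separating the two times.* By compactness there is $(t_0,s_0)\in[0,T]^2$ such that $S$ is unchanged when $(t,s)$ is restricted to any relative neighbourhood of $(t_0,s_0)$. Since $u$ and $v$ are bounded, $(t_0-s_0)^2\le C\delta$. If $t_0$ or $s_0$ were zero, Lemma 3.1 would give $S\le k_0+o(1)$ as $\delta\to0$. So we can fix $\delta$ with $t_0,s_0>0$.

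Put $b=2(t_0-s_0)/\delta$ and
$$\pi_1(t)=\varepsilon t+\frac{(t_0-s_0)^2}{\delta}+b(t-t_0)+\frac3\delta(t-t_0)^2,\qquad \pi_2(s)=b(s-s_0)-\frac3\delta(s-s_0)^2 .$$
With $R=\big((t-t_0)^2+(s-s_0)^2\big)/\delta$, we have
$$R\le\pi_1(t)-\pi_2(s)-\frac{(t-s)^2}\delta-\varepsilon t\le3R. \tag{3.1}$$
Define
$$\overline u=\max_{t\in[0,T]}\big(u(t)-\pi_1(t)\big),\qquad\underline v=\min_{s\in[0,T]}\big(v(s)-\pi_2(s)\big).$$
By (3.1) and the choice of $(t_0,s_0)$, $\operatorname{ess\,sup}(\overline u-\underline v)=S$.

*Step 2: boundary values.* Let $w=u-\pi_1$, and let $t_*$ minimize $\pi_1$ on $[0,T]$. Lemma 2.1 with $z=\max\{w(0),w(t_*)\}$ gives $\overline u+\min\pi_1\in W_0^{1,p}(\Omega)$. Likewise $\underline v+\max\pi_2\in W^{1,p}_0(\Omega)$. By (3.1), $\min\pi_1\ge\max\pi_2$ on $[0,T]$. Hence, for $0<k<S$,
$$\varphi=(\overline u-\underline v-k)_+\in W_0^{1,p}(\Omega),\qquad\varphi\not\equiv0 .$$

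*Step 3: elliptic comparison.* Now let $z=\overline u-\varphi=\min\{\overline u,\underline v+k\}$. If $w(x,t)>z(x)$, then $w(x,t)-\underline v(x)>k$, and (3.1) gives $(t-t_0)^2<\delta(S-k)$.

Take $k$ so close to $S$ that this inequality forces $t>0$ and $\pi_1'(t)>b+2\varepsilon/3$. Then $z\ge w(0)$ and $(w(t)-z)_+\le\varphi$. Moreover, $\mathcal Aw=\beta(u_t)\ge\beta(b+2\varepsilon/3)$ on $\{w>z,\ w_t>0\}$. By (2.2),
$$E(\overline u)+\beta(b+2\varepsilon/3)\int\varphi\le E(\overline u-\varphi).$$
Since $\pi_2'(s_0)=b$, the symmetric argument gives, for $k$ close to $S$,
$$E(\underline v)-\beta(b+\varepsilon/3)\int\varphi\le E(\underline v+\varphi).$$
Passing from $(\overline u,\underline v)$ to $(\overline u-\varphi,\underline v+\varphi)$ only exchanges the two gradients on $\{\varphi>0\}$. So the energies cancel when we add the inequalities, leaving
$$\big(\beta(b+2\varepsilon/3)-\beta(b+\varepsilon/3)\big)\int\varphi\le0 .$$
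This is a contradiction. ∎

## 4. Continuity of weak solutions and Harnack's inequality

From now on we consider (1.1). It is invariant under $u\mapsto au+b$ and under $(x,t)\mapsto(rx,r^{p'}t)$. Put
$$Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^{p'},t_0+r^{p'}).$$
These are the balls of the metric $\max\{|x-y|,|t-s|^{1/p'}\}$.

We use the Moser–Serrin local maximum estimate ([Se], [PS, Ch. 7]). Suppose $W\ge0$ and $-\Delta_pW\le VW^{p-1}$ in $B_1$, where $V\in L^q$ and $q>\max\{1,n/p\}$. Then $\sup_{B_{1/2}}W\le C\|W\|_{L^p(B_1)}$, with $C=C(n,p,q,\|V\|_q)$.

**Lemma 4.1.** If $u\in W^{1,p}(B_r\times(t-r^{p'},t))$ solves (1.1), then
$$\|u(t)\|_{L^\infty(B_{r/2})}\le Cr^{-n/p}\Big\|\max_{t-r^{p'}\le s\le t}|u(s)|\Big\|_{L^p(B_r)} .$$
The same holds for every ball $B_r\subset\mathbb R^n$ if $u$ is a weak solution with datum in $W_0^{1,p}(\Omega)$, extended by zero, and $t\ge r^{p'}$.

*Proof.* Rescale to $B_1\times(0,1)$. Let $M_0=\max_s|u(s)|$, and normalize $\|M_0\|_{L^p(B_1)}=1$. Put $w=s^nu$ and $M=\max_sw$, so that $0\le M\le M_0$. On $\{w_s>0\}$,
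$$s^nu_s>-ns^{n-1}u\ge-nM^{1-1/n}M_0^{1/n}.$$
Since $\Delta_pw=J(s^nu_s)$, Corollary 2.2(b) gives
$$-\Delta_pM\le V(1+M)^{p-1},\qquad V=n^{p-1}M_0^{(p-1)/n}. \tag{4.1}$$
Here $\|V\|_{L^{np'}(B_1)}\le C$. The local maximum estimate for $1+M$ gives $u(1)\le M\le C$ in $B_{1/2}$. The same applies to $-u$.

For the Dirichlet problem, derive (4.1) in $\Omega$. Lemma 2.1 with $z=0$ gives $M\in W_0^{1,p}(\Omega)$. Testing with $\varphi\min\{1,M/\varepsilon\}$ shows that the zero extension of $M$ satisfies (4.1) in $\mathbb R^n$, and we conclude as before. ∎

**Lemma 4.2.** A local weak solution in $Q_2$ satisfies
$$\iint_{Q_1}\big(|u_t|^p+|Du|^p\big)+\|u\|^p_{L^\infty(Q_{1/4})}\le C\iint_{Q_2}|u|^p .$$

*Proof.* Take $\chi\in C_c^\infty(Q_2)$ with $0\le\chi\le1$ and $\chi=1$ on $Q_1$. Let $l=p+p'=pp'$. Test the equation with $\chi^l(u(t)-u(t-\tau))/\tau$, use the convexity of $|\xi|^p$, and let $\tau\downarrow0$. This gives
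$$\iint\chi^l|u_t|^p\le C\iint\chi^{l-1}\big(|Du|^p+|u_t||Du|^{p-1}\big).$$
By Young's inequality, $\iint\chi^l|u_t|^p\le C\iint\chi^p|Du|^p$. Testing with $\chi^pu$ gives
$$\iint\chi^p|Du|^p\le\varepsilon\iint\chi^l|u_t|^p+C_\varepsilon\iint|u|^p .$$
Together these prove the integral bound. That bound controls $\max_{|t|\le1}|u|$ in $L^p(B_1)$, so Lemma 4.1 gives the $L^\infty$ bound. ∎

Let $u^*$ and $u_*$ denote the pointwise essential upper and lower limits of $u$ in space-time. They are finite by Lemma 4.2.

**Lemma 4.3.** If $u$ is a local weak solution, then $u^*$ is a viscosity subsolution and $u_*$ is a viscosity supersolution.

*Proof.* Suppose $u^*-\phi$ has local maximum $0$ at the origin, where $\phi$ is an allowed test function. Put $a=\phi_t(0,0)$, and suppose that $J(a-2\varepsilon)>\Delta_p\phi(0,0)$ for some $\varepsilon>0$.

Let $P(x)=\phi(x,0)+|x|^4$. In the flat case, take instead $P(x)=\phi(0,0)+(C+1)|x|^k$. For small $r$ there is a constant $h'$ with $\Delta_pP\le h'<J(a-2\varepsilon)$ in $B_r$, and
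$$w:=u-at-2\varepsilon|t|\le\phi(x,0)-\varepsilon|t|\quad\text{in }B_r\times[-r,r].$$
Let $z=P-\sigma$ with $\sigma>0$ small. Then $z\ge w(-r)$, and $(w(t)-z)_+$ is supported in $\overline B_{r/2}$. On $\{w_t>0\}$ we have $\Delta_pw=J(u_t)\ge J(a-2\varepsilon)$.

Corollary 2.2(a) gives $w\le z$. Hence $u^*(0,0)\le\phi(0,0)-\sigma$, a contradiction. The claim for $u_*$ is symmetric. ∎

**Lemma 4.4.** There are $c,\nu>0$, depending only on $n$ and $p$, with the following property. Let $v\ge0$ be a viscosity supersolution in $Q_{50}$, let $(x_1,t_1)\in Q_1$, and let $0<\rho\le1$. If $v(t_1)\ge m$ on $\overline B_\rho(x_1)$, then $v\ge c\rho^\nu m$ in $Q_1\cap\{t\ge t_1+\frac14\}$.

*Proof.* Put $\tau_0=(\rho/16)^{p'}$, $\tau=t-t_1+\tau_0$ and $s=|x-x_1|/(16\tau^{1/p'})$. On the set $\{s\le1,\ t_1\le t<1\}\subset Q_{50}$, define
$$\phi=m(\tau_0/\tau)^\kappa\Psi(s),\qquad\Psi(s)=(1-s^{2p'})^2 .$$
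This function is flat at $x=x_1$. The inequality $J(\phi_t)\le\Delta_p\phi$ reads
$$J\big(-\kappa\Psi+s|\Psi'|/p'\big)\le16^{-p}|\Psi'|^{p-2}\big((p-1)\Psi''+(n-1)\Psi'/s\big).$$
Since $\Psi'(1)=0<\Psi''(1)$, it holds on some interval $[s_0,1)$ for all $\kappa\ge0$. On $[0,s_0]$ the right side is bounded and $\Psi$ is positive, so it holds there for large $\kappa$.

Hence $v-\phi+\varepsilon/(1-t)$ has no interior minimum. It is nonnegative where $s=1$ or $t=t_1$. Letting $\varepsilon\to0$ gives $v\ge\phi$. On the stated set, $s\le\frac12$ and $\tau\le3$, so the claim holds with $\nu=\kappa p'$. ∎

**Proof of Theorem B, except the converse.**

*Continuity.* Let $0\le u\le1$ in $Q_{50}$. For small $\rho$, the set $B_1\times(-1,-\frac12)$ contains at least $c\rho^{-n-p'}$ disjoint cylinders $Q_{16\rho}(x_i,t_i)$. By Lemma 4.2, the mean of $|u_t|^p+|Du|^p$ over one of them is at most $C$.

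Let $\bar c$ be the mean of $u$ over that cylinder. By Poincaré's inequality, the mean of $|u-\bar c|^p$ is at most $C\rho^p$. Lemma 4.2, rescaled, gives $|u-\bar c|\le C\rho$ in $Q_{2\rho}(x_i,t_i)$.

Fix $\rho$ with $C\rho\le\frac14$. Then either $u\ge\frac14$ or $1-u\ge\frac14$ throughout $Q_{2\rho}(x_i,t_i)$. Lemmas 4.3 and 4.4 yield
$$\operatorname*{ess\,osc}_{Q_{1/4}}u\le(1-c)\operatorname*{ess\,osc}_{Q_{50}}u. \tag{4.2}$$
Iterating gives $u^*=u_*$. This function is a viscosity solution by Lemma 4.3.

*Harnack's inequality.* We use the point selection argument of Krylov and Safonov. Let $u\ge0$ in $Q_{50}$ and $X_0=(0,-\frac12)$, and assume $u(X_0)>0$. Put $d(X)=\frac14-\operatorname{dist}(X,X_0)$, using the metric above. Let $X_1$ maximize $d^\nu u$ on $\overline Q_{1/4}(X_0)$, and write $d_1=d(X_1)$.

Then $u\le2^\nu u(X_1)$ in $Q_{d_1/2}(X_1)$. By (4.2), $u\ge u(X_1)/2$ in $Q_{cd_1}(X_1)$. Lemma 4.4 gives
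$$u\ge c\,d_1^\nu u(X_1)\ge c'u(X_0)\quad\text{in }B_1\times[0,1).$$
After rescaling, $u(x,t)\le Cu(y,t+r^{p'})$ for $|x-y|<r$ and small $r$. Now chain $j$ such steps, with $jr^{p'}=t_2-t_1$. Since $jr\to\infty$ as $j\to\infty$, one fixed $j$ suffices to join any two points of $K$. ∎

## 5. Proof of Theorem A

By Section 4, it suffices to treat viscosity solutions.

### 5.1. A two-point inequality

For $\xi\neq0$, let
$$A(\xi)=|\xi|^{p-2}\Big(I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\Big),\qquad\Sigma(\xi)=A(\xi)^{1/2}.$$
The map $\Sigma$ is smooth and homogeneous. So if $\kappa$ is small, $|\lambda-1|\le\kappa$ and $|\zeta-\xi|\le C\kappa|\xi|$, then
$$|\sqrt\lambda\,\Sigma(\xi)-\Sigma(\zeta)|\le C'\kappa|\xi|^{(p-2)/2}. \tag{5.1}$$

**Lemma 5.1.** Let $u,v$ be viscosity solutions. Suppose $u(x,t)-v(y,s)-\phi(x,t,y,s)$ has a local maximum at a point near which $\phi$ is $C^2$. At that point put
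$$a=\phi_t,\qquad b=-\phi_s,\qquad\xi=D_x\phi,\qquad\zeta=-D_y\phi,$$
and assume $\xi,\zeta\ne0$. Let $\lambda>0$, let $O$ be orthogonal, and set $P=\sqrt\lambda\,\Sigma(\xi)O$ and $R=\Sigma(\zeta)$. Then
$$\lambda J(a)-J(b)\le H:=\sum_{i=1}^nD^2_{(x,y)}\phi\,(Pe_i,Re_i)\cdot(Pe_i,Re_i).$$

*Proof.* Apply the theorem of sums [CIL, Theorem 3.2] in the variables $(x,t)$ and $(y,s)$, and keep the spatial blocks. For each $\varepsilon>0$, this gives matrices $X,Y$ with
$$J(a)\le\operatorname{tr}(A(\xi)X),\qquad J(b)\ge\operatorname{tr}(A(\zeta)Y),\qquad\operatorname{diag}(X,-Y)\le D^2_{(x,y)}\phi+\varepsilon I .$$
Evaluate the last inequality on the vectors $(Pe_i,Re_i)$ and sum. Then use $PP^T=\lambda A(\xi)$ and $RR^T=A(\zeta)$, and let $\varepsilon\to0$. ∎

The usual comparison principle follows. *If $u,v\in C(\overline B\times[t_1,t_2])$ are viscosity solutions and $u\le v$ on the parabolic boundary, then $u\le v$.* Suppose not, and take
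$$\phi=j\big(|x-y|^k+(t-s)^2\big)+\frac{\varepsilon}{t_2-t},\qquad k>\max\{2,p'\}.$$
For small $\varepsilon$ and large $j$ there is an interior maximum, and there $a>b$. If $x\ne y$, Lemma 5.1 with $\lambda=1$ and $O=I$ gives $a\le b$. If $x=y$, flatness gives $a\le0\le b$. Either case is a contradiction.

In the next two propositions, $u\in C(\overline Q_2)$ is a viscosity solution with $\operatorname{osc}u\le1$. On the ball $\mathcal B=\{|y|^2+s^2<1\}$ we use the weight
$$N(y,s)=L\eta^{-m},\qquad\eta=1-|y|^2-s^2 .$$
Its first derivatives are bounded by $CN/\eta$ and its second derivatives by $CN/\eta^2$. The constants $c,C$ do not depend on the large parameter $L$.

### 5.2. The Lipschitz bound in space

For $p\ge2$ this bound is in [HL2]. We give a proof for all $p$, also by the Ishii–Lions method [IL].

**Proposition 5.2.** Let $m=4$, and let $L=L(n,p)$ be large. Then $|u(x,s)-u(y,s)|\le N(y,s)|x-y|$ whenever $(y,s)\in\mathcal B$ and $|x-y|\le1$.

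*Proof.* Let $\omega(r)=r-\frac13r^{3/2}$. On $(0,1]$ we have $\frac12\le\omega'\le1$ and $\omega''=-\frac14r^{-1/2}$. Suppose that $u(x,s)-u(y,s)-N\omega(|x-y|)\ge\sigma>0$ somewhere, and put
$$\phi=N(y,s)\,\omega(|x-y|)+j(t-s)^2 .$$
Fix $j$ large. On the set where $|x-y|\le 1$ and $u(x,t)-u(y,s)-\phi\ge\sigma$, uniform continuity bounds $r=|x-y|$ from below, and hence $N$ from above. So the maximum is attained. There $N\omega(r)\le1$, so $0<r\le2\eta^4/L$ and the point is interior.

Put $e=(x-y)/r$ and $\kappa=r/\eta\le r^{3/4}$. Then
$$\xi=N\omega'e,\qquad|\zeta-\xi|+|a-b|\le CN\kappa .$$
Choose $\lambda=1+\kappa\operatorname{sgn}a$. We have
$$\lambda J(a)-J(b)=\kappa|a|^{p-1}+J(a)-J(b)\ge-CN^{p-1}.$$
Indeed, the middle expression is nonnegative if $|a|$ exceeds a large multiple of $N$, and otherwise $|a|,|b|\le CN$.

Choose $O=I-2e\otimes e$. By (5.1), $P-R$ differs from $-2\sqrt{p-1}\,|\xi|^{(p-2)/2}e\otimes e$ by at most $C\kappa N^{(p-2)/2}$. The Hessian of $\omega(|\cdot|)$ is $\omega''e\otimes e+(\omega'/r)(I-e\otimes e)$. Therefore
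$$H\le N^{p-1}\Big(-cr^{-1/2}+\frac{C\kappa^2}r+\frac C\eta+\frac{Cr}{\eta^2}\Big)\le N^{p-1}\big(-cr^{-1/2}+Cr^{-1/4}\big).$$
Since $r\le2/L$, this contradicts Lemma 5.1 for large $L$. The same argument applies to $-u$. ∎

### 5.3. Time regularity above the scaling exponent

**Proposition 5.3.** Assume in addition that $u$ is $1$-Lipschitz in $x$. Let
$$0<\gamma\le1,\qquad\gamma<p-1,\qquad\theta=\frac{p-1}{p-\gamma},\qquad m=\frac1{p-1-\gamma}.$$
If $L=L(n,p,\gamma)$ is large, then $|u(y,t)-u(y,s)|\le N(y,s)(t-s)^\theta$ for $(y,s)\in\mathcal B$ and $s<t\le2$.

Note that $1/p'<\theta\le1$. If $p>2$, the choice $\gamma=1$ gives $\theta=1$. If $p\le2$, then $\theta\uparrow p-1$ as $\gamma\uparrow p-1$.

*Proof.* Fix $k>\max\{2,p'\}$ with $1/(k-1)\le p-1-\gamma$. For $t>s$, put
$$\tau=t-s,\qquad\rho=\tau^\theta,\qquad z=\frac{x-y}\rho,\qquad\phi=\rho\Big(N(y,s)+\frac{|z|^k}k\Big).$$
By the symmetry $u\mapsto-u$, it suffices to prove $u(x,t)-u(y,s)\le\phi$ for $(x,t)\in\overline Q_2$ and $(y,s)\in\mathcal B$.

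Suppose the difference is at least $\sigma>0$ somewhere. At all such points, $N\rho\le1$ and $|x-y|^k\le k\rho^{k-1}$. Uniform continuity then bounds $\tau$ from below, and hence $N$ from above. So a positive maximum is attained. Since $\rho\le1/L$, it is interior for large $L$. We work at this point, with the notation of Lemma 5.1.

*Step 1: the time derivative is large.* We have $\xi=|z|^{k-2}z$. The Lipschitz assumption gives $|\xi|\le1$, so $|z|\le1$. Hence
$$a=\frac{\theta\rho}\tau\Big(N-\frac{k-1}k|z|^k\Big)\ge\frac{\theta N\rho}{2\tau}\ge cL .$$
The choice of $\theta$ means that $(\rho/\tau)^{p-1}=\rho^{\gamma-1}$. Thus $a^{p-1}\ge cN^{p-1}\rho^{\gamma-1}$.

Put $\varepsilon=L^{-(p-1-\gamma)}$ and $\delta=N\rho/\eta$. Since $N^{-(p-1-\gamma)}=\varepsilon\eta$, we obtain
$$\frac{\delta^\gamma}\rho+\frac1\eta\le C\varepsilon a^{p-1}. \tag{5.2}$$
Differentiating $N$ gives $|\zeta-\xi|+|a-b|\le C\delta$.

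*Step 2: the gradient is much larger than $\delta$.* If $z=0$, then $\phi$ is flat in $x$, which contradicts $a>0$. So $\xi\ne0$. Define
$$\kappa=\frac\delta{|\xi|},\qquad\Gamma=\frac{|\xi|^{p-2}|z|^{k-2}}\rho=\frac{|\xi|^{p-1-1/(k-1)}}\rho .$$
By the choice of $k$ and (5.2),
$$\Gamma\le\frac{|\xi|^\gamma}\rho\le C\varepsilon\kappa^{-\gamma}a^{p-1}. \tag{5.3}$$
The weight $N$ does not depend on $x$. So the subsolution inequality at $(x,t)$ gives $a^{p-1}\le C\Gamma$. Combined with (5.3), this shows $\kappa^\gamma\le C\varepsilon$. For large $L$, therefore, $\kappa$ is small, $\zeta\neq0$, and (5.1) applies.

*Step 3: unequal weights.* Use Lemma 5.1 with $\lambda=1+\kappa$ and $O=I$. Since $|a-b|\le C\delta\le C\kappa\le C\kappa a/L$, for large $L$ we have
$$\lambda J(a)-J(b)\ge\tfrac12\kappa a^{p-1}.$$
On the other hand, (5.1)–(5.3) and $\gamma\le1$ give
$$H\le C\frac{|z|^{k-2}}\rho|P-R|^2+C\frac\delta\eta|R|^2\le C\kappa^2\Gamma+\frac{C\kappa|\xi|^{p-1}}\eta\le C\varepsilon\kappa a^{p-1}.$$
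Thus $\frac12\le C\varepsilon$, which is false for large $L$. ∎

### 5.4. Hölder continuity of the gradient

After scaling and covering, Propositions 5.2 and 5.3 give the time estimate of Theorem A and a local bound for $Du$. Fix an exponent $\theta>1/p'$ from Proposition 5.3. Dividing $u$ by $C\operatorname{osc}u$, we may assume that near $K$ it is $1$-Lipschitz in $x$ and $\theta$-Hölder in $t$ with constant $1$.

For $(x_0,t_0)$ near $K$ and small $r$, let
$$v(x,t)=\frac{u(x_0+rx,\,t_0+r^{p'}t)-u(x_0,t_0)}r,\qquad v_0=v(0),\qquad\varepsilon=r^{\theta p'-1}.$$
Then $v_0$ is $1$-Lipschitz, and $|v-v_0|\le\varepsilon$ on $\overline B_1\times[-1,0]$. Let $h^\pm\in W^{1,p}(B_1)\cap C(\overline B_1)$ solve
$$\Delta_ph^\pm=\mp J(2\varepsilon)\ \text{ in }B_1,\qquad h^\pm=v_0\ \text{ on }\partial B_1 .$$
We claim that
$$h^--2\varepsilon\le v_0\le h^++2\varepsilon. \tag{5.4}$$
Suppose $d=\max(v_0-h^+)>2\varepsilon$. The function $h^++d-\varepsilon-2\varepsilon t$ is a weak solution of (1.1), hence a viscosity solution. It lies above $v$ on the parabolic boundary of $B_1\times(-1,0)$. Comparison gives $v_0\le h^++d-\varepsilon$, contradicting the definition of $d$. The lower bound is symmetric.

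The functions $h^\pm$ are uniformly bounded in $W^{1,p}(B_1)$. By the interior estimate for the $p$-Laplacian with bounded right side [DB, To], they are also uniformly bounded in $C^{1,\alpha_0}(\overline B_{1/2})$, for some $\alpha_0=\alpha_0(n,p)>0$.

Test the difference of their equations with $h^+-h^-$. The standard monotonicity inequalities give
$$\|D(h^+-h^-)\|_{L^p(B_1)}^{\max\{p,2\}}\le C\varepsilon^{p-1}.$$
Poincaré's inequality and interpolation with the interior Lipschitz bound yield $|h^+-h^-|\le C\varepsilon^{c_0}$ in $B_{1/2}$, for some $c_0=c_0(n,p)\in(0,1]$.

By (5.4), for $\varrho\le\frac12$ the function $v_0$ is within $C(\varepsilon^{c_0}+\varrho^{1+\alpha_0})$ of an affine function on $B_\varrho$. Choose $\varrho=r^\sigma$, where $\sigma=c_0(\theta p'-1)/(1+\alpha_0)>0$, and put $r_1=r\varrho$. Then
$$\inf_{\ell\text{ affine}}\|u(t_0)-\ell\|_{L^\infty(B_{r_1}(x_0))}\le Cr_1^{1+\alpha_1},\qquad\alpha_1=\frac{\sigma\alpha_0}{1+\sigma}.$$
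This holds for all small $r_1$ and all centres near $K$. Campanato's criterion gives a uniform local $C^{1,\alpha_1}$ bound for $u(t)$. Finally, interpolation applied to $u(t)-u(s)$ gives
$$|Du(x,t)-Du(x,s)|\le C|t-s|^{\theta\alpha_1/(1+\alpha_1)}.$$
Theorem A is proved. ∎

## 6. The remaining assertions

**The converse in Theorem B.** Let $p>2$, and let $u$ be a viscosity solution. By Theorem A it is locally Lipschitz in $X=(x,t)$. The local sup-convolutions
$$u^\varepsilon(X)=\max_Y\Big(u(Y)-\frac{|X-Y|^2}{2\varepsilon}\Big)$$
are uniformly Lipschitz, semiconvex subsolutions. So $J(u^\varepsilon_t)\le\operatorname{tr}(A(Du^\varepsilon)D^2u^\varepsilon)$ a.e., where $A(0)=0$. As in [JJ], mollification and Fatou's lemma give $J(u_t^\varepsilon)\le\Delta_pu^\varepsilon$ in distributions. Semiconvexity supplies the lower bound that Fatou's lemma needs.

Let $\nabla$ be the space-time gradient, and let $u$ be differentiable at $X$. Writing $Y=X+\varepsilon q$, the maximized quantity equals
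$$u(X)+\varepsilon\big(\nabla u(X)\cdot q-|q|^2/2\big)+o(\varepsilon),$$
uniformly for bounded $q$. The maximizers $q$ are bounded, so they tend to $\nabla u(X)$. They equal $\nabla u^\varepsilon(X)$ wherever this exists. Thus $\nabla u^\varepsilon\to\nabla u$ boundedly a.e. along any sequence $\varepsilon\to0$, and $J(u_t)\le\Delta_pu$ in distributions. The same argument for $-u$ gives equality. ∎

**Proof of Theorem C(ii).** By Lemma 4.1, $u$ is bounded on $\Omega\times[t_1,t_2]$ whenever $0<t_1<t_2$. On such an interval, (4.1) becomes $-\Delta_pM\le C$ with $M\in W_0^{1,p}(\Omega)$.

Elliptic comparison gives $|u(t)|\le C(t)\,\mathcal T$ for $t>0$, where $\mathcal T\in W_0^{1,p}(\Omega)$ solves $-\Delta_p\mathcal T=1$. In a Lipschitz domain $\mathcal T\in C_0(\Omega)$. Hence $u(t),v(t)\in C_0(\Omega)$ for $t>0$, and the first assertion follows from part (i).

Now let $p=n$ and $u(0)=v(0)=g$, extended by zero. Fix $x\in\Omega$, and put $r=t^{1/p'}$ with $t$ small. Let $\bar c$ be the mean of $g$ over $B_r(x)$ if $B_r(x)\subset\Omega$, and let $\bar c=0$ otherwise. In the second case $|B_{2r}(x)\setminus\Omega|\ge cr^n$. So in both cases Poincaré's inequality gives
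$$\|g-\bar c\|_{L^p(B_r(x))}\le Cr\|Dg\|_{L^p(B_{2r}(x))}.$$
Also $\max_{s\le t}|u(s)-g|\le r\big(\int_0^t|u_s|^p\,ds\big)^{1/p}$. Lemma 4.1, applied to $u-\bar c$, gives
$$|u(x,t)-\bar c|\le C\big(\|Dg\|_{L^n(B_{2r}(x))}+\|u_t\|_{L^n(\Omega\times(0,t))}\big).$$
The right side tends to zero as $t\to0$, uniformly in $x$. The same holds for $v$, with the same $\bar c$. So the nonincreasing function $\|u(t)-v(t)\|_\infty$ tends to zero as $t\downarrow0$, and therefore vanishes identically. ∎

**Proof of Theorem D.** By [HL1, Section 2],
$$\|Du(t)\|_p\le e^{-\mu t}\|Dg\|_p,\qquad\int_t^\infty\|u_s\|_p^p\,ds\le\tfrac1p\|Du(t)\|_p^p .$$
Lemma 4.1 with $r=1$ and Poincaré's inequality then give $\|u(t)\|_\infty\le Ce^{-\mu t}$ for $t\ge1$.

Let $t_j\to\infty$ and $u_j(x,t)=e^{\mu t_j}u(x,t_j+t)$. These are solutions, bounded by a constant $L$ on $\Omega\times[-2,1]$. By Theorem A and (1.2), they converge to $e^{-\mu t}\psi$ locally uniformly, together with their spatial gradients. This proves the $C^1_{\rm loc}$ convergence and shows that $|\psi|\le L$. It remains to prove uniform convergence in $\Omega$.

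Let $\Lambda=2L+1+\mu e^\mu L$, and put
$$y_j=\max_{-1\le t\le0}\big(u_j(t)+\Lambda t\big)\ge u_j(0).$$
Lemma 2.1 with $z=u_j(0)$ gives $y_j\in W_0^{1,p}(\Omega)$. Corollary 2.2(b) gives $\Delta_py_j\ge-J(\Lambda)$. Since $e^{-\mu t}\psi+\Lambda t$ increases on $[-1,0]$, we have $y_j\to\psi$ pointwise.

For small $\varepsilon>0$, put $\tilde\psi=\psi-\varepsilon\psi^2$. Since $\Delta_p\psi$ is bounded, the chain rule gives
$$\Delta_p\tilde\psi\le C-c\varepsilon|D\psi|^p$$
against bounded nonnegative test functions in $W_0^{1,p}(\Omega)$. Set $d=y_j-\tilde\psi$, $A_l=\{d>l\}$, and
$$V=\big(|Dy_j|^{p-2}Dy_j-|D\tilde\psi|^{p-2}D\tilde\psi\big)\cdot Dd\ge0 .$$
The function $d$ is bounded uniformly in $j$. Testing with $(d-l)_+$, for $l>0$, gives
$$\int_{A_l}V+c\varepsilon\int|D\psi|^p(d-l)_+\le C|A_l| .$$
By Young's inequality, $|Dd|^p\le C(V+|D\psi|^p)$. Hence $\int_{A_{l+\sigma}}|Dd|^p\le C_\varepsilon\sigma^{-1}|A_l|$ for $0<\sigma\le1$. The Sobolev inequality for $(d-l-\sigma)_+$ now yields
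$$|A_{l+2\sigma}|\le C_\varepsilon\sigma^{-2}|A_l|^{1+1/n},$$
with $C_\varepsilon$ independent of $j$.

Let $l_0=\varepsilon(L^2+1)$. Since $d\to\varepsilon\psi^2$ pointwise, $|A_{l_0}|\to0$ as $j\to\infty$. De Giorgi's iteration lemma therefore gives $d\le l_0+\varepsilon$ for large $j$. Thus
$$u_j(0)\le\psi+\varepsilon(L^2+2)\quad\text{in }\Omega .$$
The same argument for $-u$ gives the matching lower bound. Since $\varepsilon$ and the sequence $t_j$ were arbitrary, the convergence is uniform. ∎

## References

[ATU] D. Araújo, E. Teixeira, J. M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, *Adv. Math.* 316 (2017).

[BES] S. Bortz, M. Egert, O. Saari, Sobolev contractivity of gradient flow maximal functions, arXiv:1910.13150.

[CIL] M. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

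[Co] P. Colli, On some doubly nonlinear evolution equations in Banach spaces, *Japan J. Indust. Appl. Math.* 9 (1992).

[CS] E. Carneiro, B. Svaiter, On the variation of maximal operators of convolution type, *J. Funct. Anal.* 265 (2013).

[CV] P. Colli, A. Visintin, On a class of doubly nonlinear evolution equations, *Comm. Partial Differential Equations* 15 (1990).

[DB] E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, *Nonlinear Anal.* 7 (1983).

[HL1] R. Hynd, E. Lindgren, A doubly nonlinear evolution for the optimal Poincaré inequality, *Calc. Var. Partial Differential Equations* 55 (2016); arXiv:1404.5077.

[HL2] R. Hynd, E. Lindgren, Lipschitz regularity for a homogeneous doubly nonlinear PDE, *SIAM J. Math. Anal.* 51 (2019); arXiv:1812.06281.

[IL] H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990).

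[JJ] V. Julin, P. Juutinen, A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation, *Comm. Partial Differential Equations* 37 (2012).

[LLYZ] S.-C. Lee, Y. Lian, H. Yun, K. Zhang, Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity, arXiv:2503.04384.

[OS] M. Ohnuma, K. Sato, Singular degenerate parabolic equations with applications to the $p$-Laplace diffusion equation, *Comm. Partial Differential Equations* 22 (1997).

[PS] P. Pucci, J. Serrin, *The Maximum Principle*, Birkhäuser, 2007.

[Se] J. Serrin, Local behavior of solutions of quasi-linear equations, *Acta Math.* 111 (1964).

[To] P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, *J. Differential Equations* 51 (1984).
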